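# Pokrovsky-Talapov melting in the hard-square model at large activity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Using a multiscale block diagonalisation of the diagonal transfer matrix, we determine how the period-3 phase of Baxter's hard-square model melts in a regime where the model is not integrable. We consider opposite coupling constants, $M=-L$, the case for which simulations point to a chiral transition near the Potts point and to a Pokrovsky-Talapov transition at large activity. We prove the second statement for all sufficiently large $M$, with dislocations fully included. Period-3 order persists up to a line $\log z_c=2M-(6+o(1))e^{-2M}$, beyond which the free energy has a singularity of exponent exactly $3/2$. The density and the energy thus have square-root singularities, and $\alpha=1/2$. We also obtain the amplitude of the singularity as $M\to\infty$. We then turn to the 1D hard-boson model of Rydberg chains and prove the same result at strong repulsion.

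## I. Introduction

The melting of a commensurate phase is governed by its domain walls and by the dislocations at which they meet. This old problem of surface physics [1,2] has returned with experiments on Rydberg chains [3]. For a period-3 phase, a continuous transition can be in the three-state Potts class, in the chiral class of Huse and Fisher [2], or in the Pokrovsky-Talapov (PT) class [4]. In the last case a floating phase is expected to follow, and to end at a Kosterlitz-Thouless (KT) transition. The PT transition stands out by its specific heat exponent $\alpha=1/2$. It is derived by treating the walls as free fermions, and scaling arguments indicate that dislocations do not spoil this picture for periods of three or more [5,6].

All three possibilities are believed to occur in the hard-square model. Baxter [7] solved it on a manifold that contains Potts points, and Huse [8] argued that a chiral perturbation appears off this manifold. The cut with opposite couplings was simulated by Bartelt *et al.* [9], and more precisely with tensor networks by Nyckees and Mila [10]. The latter found $\alpha\simeq1/3$ close to the Potts point. At activity $z=5$ they measured a wave-vector exponent $0.54\pm0.03$, compatible with the PT value $1/2$. For the 1D quantum version, Fendley, Sengupta and Sachdev [11] predicted a PT transition at strong coupling from second-order perturbation theory, the Bethe ansatz and the irrelevance of dislocations. Chepiga and Mila [12] supported this prediction numerically.

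Proofs of PT behaviour in non-integrable models are recent. Bonetto and Mastropietro [13] treated an interacting fermionic chain, and Giuliani, Mastropietro, Renzi and Toninelli [14] treated interacting dimers. Both works use the fermionic renormalisation group and concern models without dislocations. For hard squares, a dislocation creates three walls. This odd number makes it a non-local operator in the fermionic language.

In the present paper, we prove that the transition on the cut of Refs. [9,10] has the PT singularity at large activity. We do not use fermions to handle the dislocations. We remove them scale by scale with local rotations, and we control what is left by the repulsion between three walls.

Section II introduces the model and the Hamiltonian of the walls. Section III states the results, and Section IV discusses their scope. The proofs are in the appendices.

## II. The model

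Each site of the square lattice carries $n_{x,y}\in\{0,1\}$, and nearest neighbours cannot both be occupied. An allowed configuration has the weight

$$\exp\sum_{x,y}n_{x,y}\Big[\mu+Mn_{x+1,y+1}+Ln_{x+1,y-1}+h\cos\tfrac{2\pi(x-y)}3\Big],$$

where $z=e^\mu$. The field $h$ only serves to detect period-3 order and is otherwise zero. We take $L=-M$ with $M=1/T$, and we denote by $p$ the logarithm of the partition function per site. We set

$$\mu=2M+\delta,\qquad \eta=e^{-M/2},\qquad g=\eta^4=e^{-2M}.$$

We use $x+y$ as time and $u=x-y$ as space. A zigzag row is then a chain $(n_u)$ with $n_un_{u+1}=0$. We define

$$w_u=n_{u-1}n_{u+1},\qquad q_u=(1-n_{u-1})(1-n_u)(1-n_{u+1}),\qquad \pi_u=n_{u-2}n_un_{u+2}.$$

There is a *wall* at $u$ if $w_u=1$, and a *defect* if $q_u=1$. A configuration without defects is a sequence of spacings 2 and 3, which we call tiles. The walls are the tiles of length 2. The three period-3 crystals are denoted by $\Omega_a$, $a\in\mathbb Z_3$.

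Let $N$, $W$, $Q$ and $O$ be the sums of $n_u$, $w_u$, $q_u$ and $n_u\cos(2\pi u/3)$. The hard-core constraint gives

$$q_u=1-n_{u-1}-n_u-n_{u+1}+w_u.\tag{1}$$

Let $d_u$ remove a particle at $u$. Along the time direction we have $e^{Mnn'}=e^{M(n+n')/2}\eta^{|n-n'|}$. Using Eq. (1) and extracting a factor $e^M$ per site, the transfer matrix becomes

$$\mathcal T=DF_eF_o,\qquad D=e^{-A},\qquad A=MQ-\delta N-hO,\tag{2}$$

where $F_e$ and $F_o$ are the products of $1+\eta(d_u+d_u^T)$ over even and odd $u$.

At large $M$ the walls will be described by

$$K=\sum_u\Big[\,|\chi_u\rangle\langle\chi_u|+\gamma\,\pi_u+Gq_u\Big],\qquad \chi_u=|101001\rangle-|100101\rangle,\tag{3}$$

where $\chi_u$ lives on the sites $u,\dots,u+5$. The first term moves a wall by three sites, and the second is a contact repulsion. We assume $1\le\gamma\le2$ and $G\ge2$. This Hamiltonian conserves $W$, whereas the hard-square model does not, because of dislocations $222\leftrightarrow33$.

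For an interval $I$, let $\mathcal A_I$ be the algebra of matrices on the allowed configurations of $I$ that do not change the two outermost sites at either end. Let $K_I$ be the sum of the terms of $K$ supported in $I$. To measure operators at an even length scale $\ell$, we set

$$\Lambda_I=(K_I+\ell^{-2})^{1/2},\qquad \|v\|_{I,\ell}=\|\Lambda_I^{-1}v\Lambda_I^{-1}\|.$$

With $I_j=[-j\ell,j\ell]$ and $\tau_x$ the translation by $x$, a *perturbation at scale $\ell$* and its norm are

$$\Phi=\frac1\ell\sum_{x\in2\mathbb Z}\sum_{j\ge1}\tau_xv_j,\qquad v_j=v_j^T\in\mathcal A_{I_j},\qquad \|\Phi\|_\ell=\sum_je^j\|v_j\|_{I_j,\ell}.\tag{4}$$

We write $e(H)$ for the ground-state energy per site on long open chains. Boundary terms do not affect it, so we identify sums of local terms that differ by a regrouping. A constant in a Hamiltonian is understood per site. Summing the local bounds shows that a real perturbation satisfies

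$$\pm\Phi\le C\|\Phi\|_\ell\,(K+\ell^{-3}).\tag{5}$$

## III. Results

### A. Ferro-antiferromagnetic case

Below, $o(1)$ denotes a quantity that tends to zero as $M\to\infty$, uniformly in the other variables, and $t_+=\max(t,0)$.

**Theorem 1.** There are $M_0$ and $c>0$ such that, for every $M\ge M_0$, there is a critical value

$$\mu_c=2M-(6+o(1))\,e^{-2M}$$

with the following properties. Let $t=\mu-\mu_c$, with $|t|\le ce^{-2M}$.

(i) There are constants $p_c$ and $\rho_c$ such that

$$p=p_c+\rho_ct+(1+o(1))\,\frac{2e^M}{27\sqrt3\,\pi}\,t_+^{3/2}+O(|t|^{8/5}).\tag{6}$$

The constant in the last term may depend on $M$.

(ii) For sufficiently small $t>0$, the density (either one-sided derivative of $p$) satisfies

$$\rho-\rho_c=(1+o(1))\,\frac{e^M}{9\sqrt3\,\pi}\,t^{1/2}.$$

For $t<0$, one has $\rho-\rho_c=O(|t|^{3/5})$.

(iii) For $t\le0$ there is spontaneous period-3 order: $\partial p/\partial h\,|_{h=0^+}\ge\frac13-o(1)$.

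(iv) If the point $(M,\mu_c)$ is crossed by changing the coupling to $M'$ at fixed activity, Eq. (6) holds with $t=2(M-M')$ and a different linear coefficient. The energy then has a singularity of order $(T-T_c)^{1/2}$ above $T_c$.

The density and the energy are therefore continuous at the transition, and $\alpha=1/2$ exactly. This excludes a first-order transition, the Potts class, and the chiral value $\alpha=1/3$ proposed in Ref. [10] for the vicinity of the Potts point.

### B. Stability of the Pokrovsky-Talapov point

Theorem 1 follows from a stability property of $K$. The perturbation in the next statement may create walls and defects in any local way.

**Theorem 2.** There are positive constants $\ell_0,m_0,\varepsilon_0,C$, independent of $\gamma$ and $G$, with the following property. Let $\Phi(m)$, $|m|\le m_0$, be a continuous family of real perturbations with $\|\Phi(m)\|_{\ell_0}\le\varepsilon\le\varepsilon_0$. Then there is $m_c$, with $|m_c|\le C\varepsilon$, such that for every real perturbation $\Theta$ with $\|\Theta\|_{\ell_0}\le\varepsilon$ the Hamiltonian

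$$H(s)=K+m_cW+\Phi(m_c)+s(W+\Theta),\qquad |s|\le m_0/2,$$

satisfies the following.

(a) For some constants $e_c$ and $e_c'$,

$$e(H(s))=e_c+e_c's-a(s)(-s)_+^{3/2}+O(|s|^{8/5}),\qquad \Big|a(s)-\frac2{9\pi}\Big|\le C\varepsilon.$$

(b) For $s\ge0$ there are states whose energy per site tends to $e(H(s))$, and in which the average of every $o\in\mathcal A_I$ differs from its value in $\Omega_0$ by at most $C\varepsilon e^{|I|}\|o\|$.

The mechanism is the one identified in Refs. [5,6]. At the PT point, the creation of three walls has scaling dimension $9/2$, larger than the dimension $3$ of space-time. We prove a weaker estimate, which still contracts the perturbation at each change of scale.

The use of local rotations, and the bound of block-diagonal terms by the unperturbed Hamiltonian, come from the theory of gapped phases [15–17]. Here $K$ is gapless, so the range of the rotations grows without limit and one parameter has to be tuned.

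### C. Results for the hard-boson model

The quantum version of the model [11] acts on the same constrained chain:

$$H=\sum_u\big[-\omega(d_u+d_u^T)+Un_u+Vw_u\big].$$

**Corollary.** For sufficiently large $V/\omega$ there is a critical value $U_c=-3V+(\frac{13}3+o(1))\,\omega^2/V$ such that, with $t=U_c-U$ and $|t|\le c\,\omega^2/V$,

$$e(H)=e_c-\rho_ct-(1+o(1))\,\frac{2\sqrt{2V}}{27\sqrt3\,\pi\omega}\,t_+^{3/2}+O(|t|^{8/5}).$$

For $t\le0$ there is spontaneous period-3 order. Here $o(1)$ refers to $V/\omega\to\infty$.

The leading value of $U_c$ is the one found in Ref. [11]. What is added is the proof that the exponent survives all higher orders at finite $V/\omega$.

## IV. Discussion

At large activity, the PT character of the transition no longer depends on fits of effective exponents or on a scaling argument for the dislocations. Since $\alpha=1/3$ at Baxter's Potts point, the exponent must change along the boundary of the period-3 phase. In particular, a chiral transition with $\alpha=1/3$ cannot extend to infinite activity. If the shift of the wave-vector is identified with the excess density, as is usual, Theorem 1(ii) is the statement $\bar\beta=1/2$.

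Several questions remain open.

- We have not estimated $M_0$, so the theorem says nothing about the particular point $z=5$, and it does not locate the Lifshitz point.
- For $t>0$ we control the thermodynamics but not the long-distance correlations. The loss of period-3 order, the algebraic decay in the floating phase and the KT transition are not proved.
- At fixed $M$, the amplitude in Eq. (6) is confined to a narrow interval, but we have not shown that it converges as $t\to0$.

## Appendix A: The wall Hamiltonian

Constants $c$ and $C$ are independent of $\gamma$, $G$ and the scale.

We use Barta's inequality twice. If a real symmetric matrix has non-positive off-diagonal entries, and if $K\psi\ge\lambda\psi$ pointwise for some $\psi>0$, then $K\ge\lambda$. Without defects, we label the walls by their positions $x_1<x_2<\dots$ in the sequence of tiles. If $\psi$ is an eigenfunction of the free lattice Laplacian in these variables, with eigenvalue $\lambda$, then

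$$K\psi=\lambda\psi+\sum_{\text{blocked moves}}(\psi'-\psi)+\gamma\,(\text{number of contacts})\,\psi,\tag{A1}$$

where $\psi'$ is the value that the blocked move would reach. A contact blocks two moves. Since $\gamma\ge1$, its contribution is non-negative as soon as the product of the two ratios $\psi'/\psi$ is at least $1/4$.

Let $\Xi_a(I)$ be the sum, with unit coefficients, of all configurations of $I$ with no defect, one wall, and the crystal $\Omega_a$ on the left.

**Lemma 1.** Let $|I|\ge40$.

(a) The kernel of $K_I$ is spanned by the $\Omega_a(I)$ and the $\Xi_a(I)$. These six vectors differ on the outermost sites. The gap above them is at least $c|I|^{-2}$.

(b) If $[u-1,u+1]\subset I$, then $w_u\le C(|I|K_I+|I|^{-1})$.

(c) For small $m$, $e(K+mW)=-\frac2{9\pi}(-m)_+^{3/2}+O(m^2)$.

*Proof.* (a) With a defect, $K_I\ge G$. Without defects, $K_I$ conserves the number of walls and the first and last particles. With one wall it is the Laplacian of a path. With more walls, keep only the moves of the first wall and its contact with the second. This gives disjoint paths of length at most $|I|$, each with a potential $\gamma\ge1$ at one end.

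(b) Starting from a configuration with $w_u=1$, move that wall towards the farther end of $I$. Stop after $\lfloor|I|/10\rfloor$ steps, or earlier if the next spacing is not 3. In the second case the last configuration has a potential energy of at least 1. In both cases, Cauchy-Schwarz bounds the square of a function at the start of the path by $C|I|$ times its energy on the path, plus $C|I|^{-1}$ times its squared norm on the path. Different starting configurations give disjoint paths, so the bounds can be summed.

(c) Consider a ring of $P$ tiles with $n$ walls. For $\gamma=2$ this is the free-fermion chain, with ground-state energy

$$\mathcal E(n,P)=2n-2\,\frac{\sin(\pi n/P)}{\sin(\pi/P)}.$$

This is an upper bound for $\gamma\le2$.

For the lower bound, put $y_i=x_i+i$ and $\psi=\prod_{i<j}\sin[\pi(y_j-y_i)/(P+n)]$. The free eigenvalue is $\mathcal E(n,P+n)$. At a contact, the factor of the pair itself contributes at least $1/4$ to the product of the two ratios. Every other wall contributes at least 1, by log-concavity of the sine. Hence the energy is at least $\mathcal E(n,P+n)$.

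The ring has $3P-n$ sites. At wall density $w$ per site, both bounds are $3\pi^2w^3(1+O(w))$ per site, and the lower one is positive for $w>0$. Minimising after adding $mw$ gives the formula.

Finally, defects cut the chain into independent pieces. Joining copies of a piece costs at most 2 per junction, so its energy is at least the defect-free energy density times its length, minus 2. As $G\ge2$, defects do not lower the energy density. ∎

The next lemma expresses the repulsion between three walls. Fix the crystals at $-\infty$ and $+\infty$ to be those of some $\Omega_a$ or $\Xi_a$. Call a configuration *excited* if it contains a defect or at least three walls. Its radius $R$ is the largest $|u|$ at which there is a wall or a defect. The span of the excited configurations is invariant under $K$.

**Lemma 2.** There is $\ell_0$ such that the following holds for $R_0\ge\ell_0$, with $\bar R=\max(R,R_0)$.

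(a) On excited configurations, $K\ge55\,\bar R^{-2}$.

(b) Let $\xi$ be supported on excited configurations with $R\le R_0$. Put $\|\xi\|_*=\sup|\langle f,\xi\rangle|/\|K^{1/2}f\|$, over finitely supported excited $f$. Let $\ell'\ge4R_0$, $J=[-4\ell',4\ell']$ and $\Lambda=(K_J+\ell'^{-2})^{1/2}$. Then there is $\varphi$, linear in $\xi$ and supported on excited configurations with $R\le\ell'$, such that

$$\|\Lambda\varphi\|\le C\|\xi\|_*,\qquad \|\Lambda^{-1}(\xi-K_J\varphi)\|\le C(R_0/\ell')^{9/4}\|\xi\|_*.$$

*Proof.* (a) With a defect the claim is clear. Otherwise suppose that the last wall is at $u=R$; the other case is its mirror image. Freeze all walls except the two that precede it, and keep only those of their moves that leave the last wall at $u=R$ the farthest from the origin. These two walls occupy positions $1\le x_1<x_2\le k$, with $k\le2R/3+1$. They pay $\gamma$ when $x_2=x_1+1$ and when $x_2=k$.

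Set $\theta=\pi/(2k+16)$, $y_1=x_1-\frac12$, $y_2=x_2+\frac32$, and

$$\psi=\cos\theta y_1\,\cos\theta y_2\,\sin\theta(y_1+y_2)\,\sin\theta(y_2-y_1)>0.$$

This function is proportional to $\cos3\theta y_1\cos\theta y_2-\cos\theta y_1\cos3\theta y_2$. Its free eigenvalue is therefore $\lambda=4\sin^2\frac\theta2+4\sin^2\frac{3\theta}2$.

In Eq. (A1), $\psi'=\psi$ at the left end and $\psi'\ge0$ at the right end. At a mutual contact, the cosines contribute at least 1 to the product of the ratios, by log-concavity. The two sines contribute at least

$$\Big(1-\frac{\sin^2\theta}{\sin^24\theta}\Big)\frac{\sin^22\theta}{\sin^23\theta}\ge\frac89\cdot\frac49>\frac14.$$

So the energy is at least $\lambda$. This quantity decreases with $k$, and for $k=2\bar R/3+1$ it behaves as $(45\pi^2/8)\bar R^{-2}$ at large $\bar R$. Since $45\pi^2/8>55$, (a) follows.

(b) We use Agmon's method [18], and we may take $\xi$ real. Let $\varphi$ vanish for $R>\ell'$ and solve $K\varphi=\xi$ for $R\le\ell'$. With $F=(\bar R/R_0)^{9/4}$, which equals 1 on the support of $\xi$,

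$$\langle F\varphi,KF\varphi\rangle=\langle F\varphi,\xi\rangle+\sum_{\{\sigma,\sigma'\}}(F(\sigma)-F(\sigma'))^2\varphi(\sigma)\varphi(\sigma').$$

The sum runs over pairs of configurations related by one move.

Without defects, only the two extreme walls can change $\bar R$. If their distances to the origin differ by $i$, the three possible changes are at most $3$, $\min(i,3)$ and $(3-i)_+$. Their squares add up to at most 18. Since $9(9/4)^2<46$, the sum above is at most $46\|F\varphi/\bar R\|^2$ for large $\ell_0$. With defects it is at most $C\|F\varphi/\bar R\|^2$, while $K\ge2$.

By (a), the sum can be absorbed in the left-hand side. This gives

$$\|K^{1/2}F\varphi\|+\|F\varphi/\bar R\|\le C\|\xi\|_*.$$

The first claim follows. Moreover, the energy of $\varphi$ in the region $R\ge\ell'/2-3$ is at most $C(R_0/\ell')^{9/2}\|\xi\|_*^2$.

Let $\kappa(R)$ increase linearly from 0 at $\ell'/2$ to 1 at $\ell'$, and be constant elsewhere. For every excited $f$,

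$$\langle f,K_J\varphi-\xi\rangle=\langle\kappa f,K_J\varphi\rangle.$$

Only a bounded number of moves change $R$, so $\|K_J^{1/2}\kappa f\|\le C\|\Lambda f\|$. Cauchy-Schwarz gives the second claim. ∎

A rotation with a sharp support costs too much kinetic energy at its ends. Averaging over the support removes this cost.

**Lemma 3.** For $2\ell'\le r<3\ell'$, let $J_r=[-r,r]$ and $s_r=-s_r^T\in\mathcal A_{J_r}$. Suppose that $\|s_r\|\le\sigma$ and $\|\Lambda_{J_r}s_r\Lambda_{J_r}^{-1}\|\le\sigma$ at scale $\ell'$. Then the average $s$ of the $s_r$ satisfies, for every $I\supset J$,

$$\|\Lambda_Is\Lambda_I^{-1}\|=\|\Lambda_I^{-1}s\Lambda_I\|\le C\sigma.$$

*Proof.* For a given $r$, consider the terms $k$ of $K_I$ that lie inside $J_r$ or commute with $s_r$. They include every $Gq_u$, because a three-site term crossing an end of $J_r$ sees only its two outermost sites. For these terms, $\sum_k\|k^{1/2}s_rf\|^2\le C\sigma^2\|\Lambda_If\|^2$.

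The remaining terms are hopping or contact terms crossing an end. Each is bounded by $C$ times a sum of a few $w_u$. Such a $w_u$ either lies in $J_r$ or commutes with $s_r$. In both cases, Lemma 1(b) gives $\|k^{1/2}s_rf\|^2\le C\sigma^2\ell'\|\Lambda_If\|^2$.

A given $k$ crosses an end for at most six values of $r$, and there are at most $C\ell'$ such terms. After averaging, their total contribution is at most $C\ell'\cdot\ell'^{-2}\cdot\sigma^2\ell'\|\Lambda_If\|^2$. The equality of the two norms follows by transposition. ∎

## Appendix B: Renormalisation step

We consider Hamiltonians of the form

$$H=E+K+Z+mW+\Phi^0+\Phi^1.\tag{B1}$$

Here $\Phi^0$ and $\Phi^1$ are perturbations at scale $\ell$, and each term of $\Phi^1$ annihilates the three crystals. The operator $Z$ is a finite sum of terms $\ell_i^{-1}\sum_{x\in2\mathbb Z}\tau_xz_i$ with $\ell_i\le\ell$. Each $z_i=z_i^T$ belongs to $\mathcal A_I$, with $I=[-4\ell_i,4\ell_i]$, and satisfies

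$$|\langle f,z_if'\rangle|\le\zeta_i\|K_I^{1/2}f\|\,\|K_I^{1/2}f'\|.$$

We put $\zeta=\sum_i\zeta_i$, so that $\pm Z\le C\zeta K$ when $Z$ is real. Complex coefficients are allowed, and bras denote transposes in the operators defined below.

**Proposition.** There are an integer $b$ and constants $B\ge1$, $x_*>0$ and $C$ with the following property. Let $\ell\ge\ell_0$ and $\epsilon=B\|\Phi^0\|_\ell+\|\Phi^1\|_\ell$, and suppose that $\epsilon$, $\zeta$ and $|m|\ell^2$ are at most $x_*$. Then there is a finite-range antisymmetric $S$ such that $e^SHe^{-S}$ has the form (B1) at scale $\ell'=b\ell$, with

$$\epsilon'\le b^{-1/5}\epsilon,\quad |E'-E|\le C\epsilon\ell^{-3},\quad |m'-m|\le C\epsilon\ell^{-2},\quad \zeta'\le\zeta+C\epsilon.$$

The map is analytic and preserves reality.

*Proof.* In this proof $C$ is independent of $b$, while $C_b$ may depend on it. The constants $C_j$ grow at most as a power of $j$, so they are absorbed by the weight $e^j$ in Eq. (4).

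**Long terms.** Terms with $j>b/20$ are simply viewed at scale $\ell'$, with index $\lceil j/b\rceil$. The prefactor in Eq. (4) costs a factor $b$, and the change of $\Lambda$ costs $b^2$. The weight gains $e^{\lceil j/b\rceil-j}$. Their norm is thus multiplied by at most $C/b$.

**Sources.** Let $v=v_j$ be one of the other terms, and write $\|v\|=\|v\|_{I_j,\ell}$.

Suppose first that $v$ belongs to $\Phi^0$. Replace it by its average over the translations by 0, 2 and 4, which does not change $\Phi^0$. The number $c_0=\langle\Omega_a,v\Omega_a\rangle$ is then independent of $a$, and $|c_0|\le\ell^{-2}\|v\|$. We move $c_0$ into $E$, and set $\hat c=c_0$ and $\Psi_a=\Omega_a$.

The vector $\xi_a=(v-\hat c)\Psi_a$ is excited. Indeed, without defects the number of walls between two copies of the same crystal is a multiple of 3.

Suppose next that $v$ belongs to $\Phi^1$, and set $\Psi_a=\Xi_a$. Because $v$ annihilates the crystals, only configurations whose wall is inside $I_j$ contribute to $v\Xi_a$, however long the chain is. The result has an excited part and a one-wall part $f(u)$. The latter lives on one residue class modulo 3.

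We subtract from $v$ a potential $\hat c=\sum_uc_uw_u$ chosen as follows. In each residue class, take three consecutive blocks of $2\lfloor j\ell/12\rfloor$ positions inside $I_j$. Let $c_u$ be constant on each block and zero elsewhere. The three constants are fixed by requiring that $f(u)-c_u$ be orthogonal to $1$, $u$ and $u^2$.

In the variable $u/j\ell$, this linear system has a uniformly bounded inverse. Testing $v\Xi_a$ against the three polynomials bounds the moments of $f$ by $C_j\|v\|/\ell$. Hence $|c_u|\le C_j\ell^{-2}\|v\|$, and Lemma 1(b) gives $\|\hat c\|_{I_j,\ell}\le C_j\|v\|$.

Each block contains equally many even and odd sites. The even translates of $\hat c$ therefore add up to a multiple of $W$, which we move into $m$. We again set $\xi_a=(v-\hat c)\Psi_a$. The bounds on $E'-E$ and $m'-m$ follow from these estimates.

**Solving for the sources.** Apply Lemma 2 to the excited part of $\xi_a$, with $R_0=(j+1)\ell$. By part (a) of that lemma, its norm $\|\cdot\|_*$ is at most

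$$n_a=C_j\|v\|\,\ell^{-1}\|\Psi_a(I_j)\|.$$

On one-wall states, $K$ is minus a second difference. The one-wall part of $\xi_a$ has three vanishing moments, so summing twice gives an exact solution supported in $I_j$ and orthogonal to $\Xi_a$. Pairing the equation with the conjugate of this solution and using the Poincaré inequality bounds its energy by $Cn_a^2$.

Adding the two solutions gives $\varphi_a$, orthogonal to $\Psi_a$. The residual $\xi_a'=\xi_a-K_J\varphi_a$ is excited, and

$$\|\Lambda\varphi_a\|\le Cn_a,\qquad \|\Lambda^{-1}\xi'_a\|\le C_jb^{-9/4}n_a.\tag{B2}$$

**The rotation.** On each interval $J_r$ of Lemma 3, define

$$s_r=\sum_a\frac{|\varphi_a\rangle\langle\Psi_a(J_r)|-|\Psi_a(J_r)\rangle\langle\varphi_a|}{\|\Psi_a(J_r)\|^2}.$$

By Eq. (B2), the hypotheses of Lemma 3 hold with $\sigma\le C_jb\|v\|$. Let $s$ be the average of the $s_r$.

We have $s\Psi_a(J)=\varphi_a$. In the case $\Psi_a=\Xi_a$ this uses the fact that $s_r$ annihilates the crystals, so that walls outside $J_r$ do not contribute. The symmetric operator

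$$v'=v-\hat c+[s,K_J]$$

therefore satisfies $v'\Psi_a(J)=\xi_a'$ and $\|v'\|_{J,\ell'}\le C_b\|v\|$. Put

$$y=\sum_a\frac{|\xi_a'\rangle\langle\Psi_a(J)|+|\Psi_a(J)\rangle\langle\xi_a'|}{\|\Psi_a(J)\|^2}.$$

Since $\|\Lambda^{-1}\Psi_a\|=\ell'\|\Psi_a\|$, Eq. (B2) gives $\|y\|_{J,\ell'}\le C_jb^{-5/4}\|v\|$. Moreover, $v'-y$ annihilates the three vectors $\Psi_a(J)$.

If $v$ came from $\Phi^0$, we put $y$ into the new $\Phi^0$ and $v'-y$ into the new $\Phi^1$.

If $v$ came from $\Phi^1$, both $v'$ and $y$ annihilate the crystals, and we put $y$ into the new $\Phi^1$. The operator $v'-y$ then annihilates the whole kernel of $K_J$. By Lemma 1(a) it is of the type $z_i$, with constant $C_b\|v\|$, and we put it into $Z$.

Changing the prefactor from $1/\ell$ to $1/\ell'$ costs a factor $b$. The terms treated so far thus give

$$\|\Phi'^0\|_{\ell'}\le Cb^{-1/4}\|\Phi^0\|_\ell,\qquad \|\Phi'^1\|_{\ell'}\le Cb^{-1/4}\|\Phi^1\|_\ell+C_b\|\Phi^0\|_\ell.\tag{B3}$$

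**Higher orders.** Let $S$ be the sum of $\ell^{-1}\sum_x\tau_xs$ over all the short terms. What remains of $e^SHe^{-S}$ is

$$(e^{\mathrm{ad}_S}-1)(Z+mW+\Phi^0+\Phi^1)+\sum_{n\ge1}\frac{\mathrm{ad}_S^n[S,K]}{(n+1)!}.\tag{B4}$$

By Lemma 3, $\mathrm{ad}_S$ maps a term of index $j$ at scale $\ell'$ to a term of index $j+8$, and multiplies its form norm by at most $\sigma_1(j+5)$. Here $\sigma_1\le C_b\epsilon$. The exponential series is therefore bounded by the factor

$$(1-8e^8\sigma_1)^{-(j+5)/8}.\tag{B5}$$

This factor is controlled if the operators in Eq. (B4) are measured at scale $\ell'$ with the stronger weight $e^{2j}$. In that norm:

- $\Phi^0$, $\Phi^1$ and $[S,K]$ are at most $C_b\epsilon$.
- $mW$ is at most $C|m|\ell'^2$, by Lemma 1(b).
- $Z$ is at most $C\zeta$. To see this, group the translates of each $z_i$ over a length $\ell'$ and use Cauchy-Schwarz.

So Eq. (B4) has norm at most $C_bx_*\epsilon$, and we add it to the new $\Phi^0$.

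We now choose $b$ so that $Cb^{-1/4}\le b^{-1/5}/3$. We next choose $B$ large enough to absorb the last term of Eq. (B3), and finally $x_*$ small. This gives $\epsilon'\le b^{-1/5}\epsilon$. The construction of $S$ is linear and the series converge uniformly, which gives analyticity. ∎

For real data $e^S$ is orthogonal. Restricting the step to a finite chain only produces boundary terms that are bounded independently of its length. Hence the step preserves $e(H)$.

## Appendix C: Critical point and critical exponent

We prove Theorem 2. Put $\ell_k=b^k\ell_0$, $\vartheta=b^{-1/5}$ and $m_0=x_*\ell_0^{-2}$, and start with the whole perturbation in $\Phi^0$. Let $m^{(k)}$ be the coefficient of $W$ after $k$ steps. As long as $|m^{(k)}|\le x_*\ell_k^{-2}$, the Proposition can be iterated, with $\epsilon_k\le C\varepsilon\vartheta^k$ and $\zeta\le C\varepsilon$.

**Tuning.** Take $s=0$, and let $x_k=m^{(k)}\ell_k^2$, a continuous function of the initial value $m$. We have $x_{k+1}=b^2(x_k+O(\varepsilon))$. Suppose that, on some closed interval of $m$, $x_k$ stays in $[-x_*,x_*]$ and covers it. Then $x_{k+1}$ does the same on a closed subinterval.

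Let $m_c$ belong to all these intervals. There the flow never stops and $m^{(k)}\to0$. Summing the increments gives $|m^{(k)}|\le C\varepsilon\vartheta^k\ell_k^{-2}$, and in particular $|m_c|\le C\varepsilon$.

**Expansion.** Now let $s$ be complex, and put $s_k=x_*\ell_k^{-2}/2$. We claim that step $k$ is defined and analytic for $|s|\le s_k$.

Suppose that this holds for all $i<k$. The $i$-th increment of $m$ is bounded by $C\varepsilon\vartheta^i\ell_i^{-2}$ on $|s|\le s_i$. By the Schwarz lemma, it differs from its value at $s=0$ by at most $C\varepsilon\vartheta^i|s|$. Therefore

$$m^{(k)}(s)=s\,(1+O(\varepsilon))+O(\varepsilon\vartheta^k\ell_k^{-2}),\tag{C1}$$

which proves the claim for small $\varepsilon_0$.

The increment $\Delta E_i(s)$ is bounded by $C\vartheta^i\ell_i^{-3}$ on the same disc. Hence $|\Delta E_i'(0)|\le C\vartheta^i\ell_i^{-1}$, and its first-order Taylor remainder is at most $C\vartheta^i\ell_i|s|^2$. Define

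$$e_c=\sum_i\Delta E_i(0),\qquad e_c'=\sum_i\Delta E_i'(0).$$

For real $s\ne0$, let $k$ be the last index with $|s|\le s_k$. Then $\ell_k$ is of order $|s|^{-1/2}$, and $\vartheta^k$ is of order $|s|^{1/10}$. Summing the remainders for $i<k$ and the tails for $i\ge k$ gives

$$E_k(s)=e_c+e_c's+O(\vartheta^k\ell_k^{-3})=e_c+e_c's+O(|s|^{8/5}).$$

By Eq. (5), the rotated Hamiltonian lies between the two operators

$$E_k+(1\pm C\varepsilon)K+m^{(k)}W\pm C\vartheta^k\ell_k^{-3}.$$

Lemma 1(c) and Eq. (C1) now give part (a).

**Ordered side.** For $s>0$ and the same $k$, Eq. (C1) gives $m^{(k)}\ge c\ell_k^{-2}$. From then on we replace $K$ by $K'=K+m^{(k)}W$ in all definitions.

Lemmas 1(b), 2 and 3 remain valid with the same proofs, because we have only added non-negative three-site diagonal terms. The kernel of $K'_J$ consists of the crystals alone, and its gap is at least $c\ell^{-2}$ at every later scale. The short terms of $\Phi^1$ can therefore be put directly into $Z$. The treatment of $\Phi^0$ and of the higher orders is unchanged. There is no longer any parameter to tune, and the flow continues forever if $\varepsilon_0$ is small. For $s=0$ it does so by the choice of $m_c$.

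In both cases, the rotated Hamiltonian after $i$ steps is bounded below by $E_i$ up to an error that vanishes as $i\to\infty$. The crystal $\Omega_0$ has energy $E_i$ up to such an error. Rotating $\Omega_0$ back thus gives states whose energy tends to $e(H(s))$.

To follow a local observable, write it as a sum of terms supported on intervals $I_j$ around its position, and sum their operator norms with weights $e^j$. The bound (B5) holds for operator norms too. Since $j$ becomes $\lceil j/b\rceil$ at each step, step $i$ multiplies the weighted sum by at most $1+C\epsilon_i$. It changes the observable by at most $C\epsilon_i$ times that sum. As $\sum_i\epsilon_i\le C\varepsilon$, part (b) follows. ∎

## Appendix D: Quantum-classical correspondence

The usual correspondence requires an infinitely anisotropic limit. Here we need an exact one at finite couplings.

### 1. Symmetric form

On an open chain $I$, we keep the terms of $A$ supported in $I$ and the flips at sites $u$ with $[u-2,u+2]\subset I$. We factorise

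$$1+\eta(d_u+d_u^T)=Y_uY_u^T,\qquad Y_u=(1+\eta d_u)(1-\eta^2)^{q_u/2}.$$

By Eq. (1), $D$ is a function of the even sites times a function of the odd sites. Each of these two factors commutes with the flips of the other parity. It follows that $\mathcal T_I$ is similar to

$$e^{-H_I}=\Gamma\Gamma^T,\qquad \Gamma=Y_e^TD^{1/2}Y_o,$$

where $Y_e$ and $Y_o$ are the products over even and odd sites. Thus $p=M-e(H)$.

Any family $\Phi_I\in\mathcal A_I$ can be written uniquely as $\Phi_I=\sum_{I'\subset I}\Phi(I')$, by inclusion-exclusion over intervals. We use the norm

$$|\Phi|_\lambda=\sum_re^{\lambda r}\max_{|I|=r}\|\Phi(I)\|.$$

### 2. Locality of the logarithm

The next lemma is a technical tool. Its proof uses the filtered real-time evolution of quantum belief propagation [19] and a bound of Lieb-Robinson type [20]. Logarithms of products of exponentials were studied in a related way in Ref. [21].

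**Lemma 4.** There is $c>0$ such that, for large $M$ and $|\delta|,|h|\le1$, one has $|H-A|_{cM}\le\eta^{1/2}$. Each first derivative in $M$, $\delta$ or $h$ satisfies $|\partial H-\partial A|_3=o(1)$. The second derivatives of $H_I$ have norm at most $C_M|I|$.

*Proof.* Replace $\eta$ by $s\eta$ in the $Y_u$, with $0\le s\le1$. At $s=0$ we have $H=A$.

Removing a particle increases $Q$, so $\|D^{1/2}d_uD^{-1/2}\|\le C$. Each layer of $\Gamma$ consists of commuting local factors. Therefore $\partial_s\Gamma=X\Gamma$, where $X$ has finite range and terms of norm $O(\eta)$. The operator $e^HXe^{-H}$ also has finite range, with terms larger by at most a factor $e^{C_1M}$.

In an eigenbasis of $H_I$, with $\Delta=E_i-E_j$, differentiating $e^{-H}=\Gamma\Gamma^T$ gives

$$(\partial_sH)_{ij}=-\frac{\Delta}{1-e^{-\Delta}}X_{ij}+(i\leftrightarrow j).$$

Set $\kappa=\eta e^{-C_1M}$ and $\hat X=X+\kappa e^HXe^{-H}$. The function $\Delta/[(1-e^{-\Delta})(1+\kappa e^\Delta)]$ is analytic for $|\mathrm{Im}\,\Delta|\le2$, and its $L^1$ norm on horizontal lines is $O(M^2)$. It is thus of the form $\int\hat f(\tau)e^{i\Delta\tau}d\tau$, with $|\hat f(\tau)|\le CM^2e^{-2|\tau|}$. We obtain

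$$\partial_sH=-\int\hat f(\tau)\,e^{i\tau H}\hat Xe^{-i\tau H}d\tau+\text{transpose},\tag{D1}$$

where $\hat X$ has finite range and terms $O(\eta)$.

Write $\tilde H=H-A$. Let $o(I,\tau)$ be the pieces of $e^{i\tau H}oe^{-i\tau H}$, for a local operator $o\in\mathcal A_{I_0}$. Terms of $A$ that are not contained in $I$ commute with $\mathcal A_I$. Hence

$$\partial_\tau o(I)=i[H_I,o(I)]+i\sum_{I'\subsetneq I}\ \sum_{J'\cap I'\ne\emptyset,\ J'\cup I'=I}[\tilde H(J'),o(I')].$$

The first term preserves the norm. Let $\mathcal F_\lambda=\sum_Ie^{\lambda|I|}\|o(I,\tau)\|$, with $\lambda\ge1$.

Fix $I'$ and the length $r$ of $J'$. The intervals that extend $I'$ on one side increase the weight by factors summing to at most $4e^{\lambda r}$. At most $r$ intervals extend it on both sides, each giving the weight $e^{\lambda r}$. For $\tau\ge0$, and symmetrically for $\tau\le0$, it follows that

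$$\partial_\tau\mathcal F_\lambda\le8|\tilde H|_\lambda\mathcal F_\lambda+2(\partial_\lambda|\tilde H|_\lambda)\mathcal F_0,\qquad \partial_\tau\mathcal F_0\le4|\tilde H|_\lambda\mathcal F_0.\tag{D2}$$

As long as $|\tilde H|_\lambda\le1/8$, we get

$$\mathcal F_\lambda\le e^{|\tau|}\big(e^{\lambda|I_0|}+2|\tau|\,\partial_\lambda|\tilde H|_\lambda\big)\|o\|.$$

Inserting this in Eq. (D1), and using invariance under translation by 6, gives

$$\partial_s|\tilde H|_\lambda\le CM^2\eta\,\big(e^{C\lambda}+\partial_\lambda|\tilde H|_\lambda\big).$$

A piece on $I$ depends only on subintervals of $I$. All sums may therefore be cut at a finite length, with bounds independent of the cutoff.

Take $\lambda=cM+1-s$. For large $M$, the decrease of $\lambda$ compensates the last term. For small $c$ we obtain $|\tilde H|_{cM}\le\eta^{1/2}$ at $s=1$, and the assumption $|\tilde H|_\lambda\le1/8$ holds throughout by continuity.

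For a derivative in $M$, $\delta$ or $h$, Eq. (D1) holds with $\hat X=-\partial A/2+O(\eta)$, again of finite range. The terms of $\partial A$ are diagonal and involve at most three sites. By Eq. (D2), their evolution changes them by $O(\eta^{1/2}|\tau|e^{|\tau|})$ in the weighted norm with $\lambda=3$. Since $\int\hat f=1/(1+\kappa)$, the second claim follows.

Differentiating Eq. (D1) once more by Duhamel's formula produces commutators of $\partial H$ with evolved local terms. Each is bounded by $C|\partial H|_3\mathcal F_1$, which gives the last claim. ∎

### 3. Effective Hamiltonian

Set $\delta=h=0$, so that $A=MQ$. We apply a finite-order Schrieffer-Wolff transformation, as in Refs. [15,22].

Since $Q$ has integer spectrum, the part of any $v\in\mathcal A_I$ that does not commute with $Q$ can be written as $-[S,MQ]$, with $S\in\mathcal A_I$ and $\|S\|\le C\|v\|/M$. Counting overlapping intervals gives the standard bound

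$$|\mathrm{ad}_S^n\Phi|_{\lambda-1}\le n!\,(C|S|_\lambda)^n|\Phi|_\lambda.$$

Each rotation therefore gains a factor $C\eta^{1/2}$ in the remainder and lowers $\lambda$ by 1. After nine rotations, $H$ is orthogonally equivalent on every interval to

$$H'=MQ+H^{\rm d}+H^{\rm r},\qquad |H^{\rm d}|_{cM-9}\le C\eta^{1/2},\qquad |H^{\rm r}|_{cM-9}\le C\eta^5,$$

where each piece of $H^{\rm d}$ commutes with $Q$.

To identify $H^{\rm d}$, fix $I$. Let $\Pi$ project on its defect-free configurations, and let $\bar\Pi=1-\Pi$. In $\Gamma=Y_e^T\eta^QY_o$, each flip and each intermediate defect costs a factor $\eta$. Removing a particle creates one, two or three defects, according to whether its spacings are $22$, $23$ or $32$, or $33$. This gives

$$\Pi\Gamma\Pi=\Pi+\eta^4\mathcal H_{oe}+O(\eta^5),\qquad \bar\Pi\Gamma\bar\Pi=O(\eta),$$

$$\bar\Pi\Gamma\Pi=\eta^2\sum_{u\ \rm odd}d_u\pi_u\Pi+O(\eta^3),\qquad \Pi\Gamma\bar\Pi=\eta^2\sum_{u\ \rm even}\Pi\pi_ud_u^T+O(\eta^3).$$

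Here $\mathcal H_{oe}$ contains the exchanges $23\leftrightarrow32$ that move a particle from an odd to an even site. Let $\mathcal H=\mathcal H_{oe}+\mathcal H_{oe}^T$ be the sum of all exchanges. Second-order perturbation theory shows that the block of $\Gamma\Gamma^T$ with eigenvalues near 1 is

$$\Pi+g\Big(\mathcal H+\sum_u\pi_u\Big)\Pi+O(\eta^5).$$

Two block diagonalisations close to the identity differ by a block-diagonal rotation $1+o(1)$. Such a rotation changes the term of order $g$ only by $o(g)$. Hence

$$H_I^{\rm d}\Pi=-g\Big(\mathcal H+\sum_u\pi_u\Big)\Pi+o(g).$$

By inclusion-exclusion, the same identification holds piece by piece for $|I|\le3/c$. The longer pieces contribute $o(g)$ to $|H^{\rm d}|_3$.

Now choose $G=M/g$. Because $\bar\Pi\le K_I/G$, the part of $H^{\rm d}(I)/g$ that acts on configurations with defects has form norm at most $\|H^{\rm d}(I)\|/M$. Finite-range bounded terms that act only on such configurations have form norm $O(1/G)$.

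Up to terms of the latter kind, counting the two neighbours of each wall gives

$$K=GQ-\mathcal H+2W-(2-\gamma)\sum_u\pi_u.\tag{D3}$$

The norm $|\cdot|_2$ controls $\|\cdot\|_{\ell_0}$. With $\gamma=1$, we conclude that

$$H'/g=K-2W+\Phi,\qquad \|\Phi\|_{\ell_0}=o(1).$$

### 4. Proof of Theorem 1

We keep the nine rotations fixed and vary $\delta$. By Lemma 4, $\partial_\delta H'=-N+o(1)$ in the norm $|\cdot|_2$. Equation (1) gives $N=(1+W-Q)/3$, and $\|Q\|_{\ell_0}=O(1/G)$. Setting $\delta=-g(6+3m)$, we find

$$H'/g=\text{const}+K+mW+\Phi(m),$$

where $\Phi(m)$ and its derivative have norm $o(1)$. Theorem 2 gives $m_c=o(1)$, which is the stated value of $\mu_c$.

By the last part of Lemma 4, linearising $H$ at the critical point changes $e(H)$ by $O(t^2)$. Theorem 2(a) then applies with $s=-t/3g$. The singular part of $p$ is

$$(1+o(1))\,g\,\frac2{9\pi}\Big(\frac{t_+}{3g}\Big)^{3/2},$$

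which proves (i).

Part (ii) follows from the convexity of $p$. For $t>0$, bound its derivatives by the difference quotients between $t$ and $(1\pm\lambda)t$. Here $\lambda$ is the square root of an upper bound on the relative error in Eq. (6). For $t<0$, use the quotient between $t$ and $2t$.

For (iii), write $H'(\delta)-H'(\delta_c)$ as $\delta-\delta_c$ times the average of $\partial_\delta H'$. This is exactly of the form covered by Theorem 2(b). By Lemma 4, the field adds $h(-O+o(1))$, up to $O(h^2)$ per site. The average of $O$ in $\Omega_0$ is $1/3$ per site. Using the states of Theorem 2(b) as trial states, we get for small $h>0$

$$p(h)\ge p(0)+h\big(\tfrac13-o(1)\big)-C_Mh^2.$$

For (iv), at fixed $\mu$ we have $d\delta=-2\,dM$, and the derivative of $A$ acquires an extra multiple of $Q$. This only adds $O(1/G)$ to $\|\Theta\|_{\ell_0}$, so the proof of (i) is unchanged. The statement about the energy follows from convexity in $M$. ∎

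### 5. Proof of the Corollary

By Eq. (1), the hard-boson Hamiltonian is, up to a constant,

$$VQ+(U+3V)N-\omega\sum_u(d_u+d_u^T).$$

It is already local, so Lemma 4 is not needed. At $U=-3V$, two Schrieffer-Wolff rotations leave a remainder $O(\omega^3/V^2)$. We now set $g=\omega^2/2V$ and $G=V/g$.

As in Ref. [11], the second-order hopping term on defect-free configurations is $-g\mathcal H$. A particle with spacings $22$, $23$ or $32$, or $33$ lowers the energy by $2g$, $g$ or $2g/3$ respectively. These contributions add up to

$$-g\Big(\tfrac89W+\tfrac23\sum_u\pi_u\Big)+\text{const}.$$

Comparison with Eq. (D3) gives $\gamma=4/3$ and

$$m=\frac{U+3V}{3g}-\frac{26}9,$$

with a perturbation of norm $o(1)$. Theorem 2 gives $U_c+3V=(26/3+o(1))\,g$, together with the stated singularity and the period-3 order. ∎

## References

[1] S. Ostlund, Phys. Rev. B **24**, 398 (1981).

[2] D. A. Huse and M. E. Fisher, Phys. Rev. Lett. **49**, 793 (1982).

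[3] H. Bernien *et al.*, Nature **551**, 579 (2017); A. Keesling *et al.*, Nature **568**, 207 (2019).

[4] V. L. Pokrovsky and A. L. Talapov, Phys. Rev. Lett. **42**, 65 (1979).

[5] D. A. Huse and M. E. Fisher, Phys. Rev. B **29**, 239 (1984).

[6] M. E. Fisher, J. Stat. Phys. **34**, 667 (1984).

[7] R. J. Baxter, J. Phys. A **13**, L61 (1980).

[8] D. A. Huse, J. Phys. A **16**, 4357 (1983).

[9] N. C. Bartelt, T. L. Einstein and L. D. Roelofs, Phys. Rev. B **35**, 4812 (1987).

[10] S. Nyckees and F. Mila, *Tensor network investigation of the hard-square model*, arXiv:2205.02508.

[11] P. Fendley, K. Sengupta and S. Sachdev, Phys. Rev. B **69**, 075106 (2004).

[12] N. Chepiga and F. Mila, Phys. Rev. Lett. **122**, 017205 (2019).

[13] F. Bonetto and V. Mastropietro, *Quantum phase transition in an interacting fermionic chain*, arXiv:1406.3580.

[14] A. Giuliani, V. Mastropietro, B. Renzi and F. Toninelli, *Rough-to-frozen transition in non-integrable dimer models*, arXiv:2611.05516.

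[15] N. Datta, R. Fernández, J. Fröhlich and L. Rey-Bellet, Helv. Phys. Acta **69**, 752 (1996).

[16] S. Bravyi, M. B. Hastings and S. Michalakis, J. Math. Phys. **51**, 093512 (2010).

[17] J. Fröhlich and A. Pizzo, Commun. Math. Phys. **375**, 2039 (2020).

[18] S. Agmon, *Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations* (Princeton University Press, 1982).

[19] M. B. Hastings, *Quantum belief propagation*, arXiv:0706.4094.

[20] E. H. Lieb and D. W. Robinson, Commun. Math. Phys. **28**, 251 (1972).

[21] T. Kuwahara, *Clustering of conditional mutual information and quantum Markov structure at arbitrary temperatures*, arXiv:2407.05835.

[22] D. Abanin, W. De Roeck, W. W. Ho and F. Huveneers, Commun. Math. Phys. **354**, 809 (2017).
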